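\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The Landau--Silin Equation via Hierarchy]{Quantitative Derivation of the Landau--Silin Equation for the 3D Dilute Fermi Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the collisionless Landau--Silin equation, the nonlinear kinetic equation for spin transport in a dilute Fermi gas, from the $N$-body Schr\"odinger equation on $\R^3$. Its coupling constant is given by the scattering length. The derivation holds on every finite time interval and has a polynomial rate. The initial state only needs finite energy per particle and a law of large numbers for its Wigner function. The proof iterates a difference hierarchy around a nonlocal intermediate dynamics and uses no compactness argument.
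\end{abstract}
\maketitle

\section{Introduction}

This paper treats the fermionic counterpart of the derivation of the Gross--Pitaevskii equation. We derive, from quantum many-body dynamics, the nonlinear equation that governs a dilute Fermi gas on the time scale set by its scattering length. It is the collisionless Landau--Silin equation
\begin{equation}\label{LS}
\partial_tW+2p\cdot\nabla_xW=ib_0[\rho,W],\qquad
\rho(t,x)=\int W(t,x,p)\frac{dp}{(2\pi)^3},\qquad W(0)=W_0,
\end{equation}
for a Hermitian $q\times q$ matrix $W(t,x,p)$. The microscopic system consists of $N$ fermions with $q$ spin states. With $\ep=N^{-1/3}$, it evolves by
\begin{equation}\label{Nbody}
i\ep\partial_t\Psi_N=H_N\Psi_N,\qquad
H_N=\sum_{j=1}^N-\Delta_{y_j}+\sum_{i<j}V_N(y_i-y_j),
\end{equation}
where $V_N(y)=\ep^{-2}V(y/\ep)$ and $V\in C_c^\infty(\R^3)$ is radial, nonnegative and not identically zero. Let $w$ be the decaying solution of $(-2\Delta+V)(1-w)=0$. Then $w=\mathfrak a/|y|$ for large $|y|$, where $\mathfrak a$ is the scattering length of $V$. We put
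\[
b_0=\int V(1-w)=8\pi\mathfrak a .
\]
For a matrix-valued Schwartz function $J(x,p)$, let $\mathrm{Op}(J)$ be the Weyl quantization of $(y,p)\mapsto J(\ep y,p)$, and set
\[
F_J=\frac1N\sum_{j=1}^N\mathrm{Op}(J)_j,\qquad \la J,W\ra=\int\tr(JW)\frac{dx\,dp}{(2\pi)^3}.
\]
The problem is to prove that $F_J$ concentrates at $\la J,W(t)\ra$ in the state $\Psi_N(t)$.

In the units of \eqref{Nbody}, the density and the Fermi momentum $k_F$ are of order one, and the scattering length is $\ep\mathfrak a$. We observe the gas for a time $\ep^{-1}$, the inverse of density times scattering length. This is also the time scale of Gross--Pitaevskii theory. The fermions travel a distance $\ep^{-1}$ in that time, which sets the size of the cloud. Collisions deflect only a fraction $\ep$ of them, but forward scattering rotates every spin by an angle of order one. For $q=2$ and $W=\frac12(f+\mathbf s\cdot\boldsymbol\sigma)$, equation \eqref{LS} contains
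\[
\partial_t\mathbf s+2p\cdot\nabla_x\mathbf s=-8\pi\mathfrak a\,\mathbf S\times\mathbf s,\qquad \mathbf S=(2\pi)^{-3}\int\mathbf s\,dp .
\]
This identical spin rotation effect goes back to Silin \cite{Si}, Leggett \cite{Le}, and Lhuillier and Lalo\"e \cite{LL}. It is the accepted explanation \cite{PFL} of the spin segregation observed in ultracold lithium \cite{Du}.

We measure the distance between \eqref{Nbody} and \eqref{LS} by
\begin{equation}\label{delta}
\delta_N(t)=\sup_{\|J\|_{W^{8,1}(\R^6)}\le1}\big\|\big(F_J-\la J,W(t)\ra\big)\Psi_N(t)\big\|,
\end{equation}
and make the following assumptions.
\begin{itemize}
\item[(a)] $\Psi_N(0)$ is antisymmetric and normalized.\footnote{Mixed states are covered by letting $\Psi_N$ take values in an auxiliary Hilbert space.}
\item[(b)] $\la\Psi_N(0),H_N\Psi_N(0)\ra\le E_0N$.
\item[(c)] $W_0$ is measurable and compactly supported, $0\le W_0\le1$, and $\la I,W_0\ra=1$.
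\end{itemize}
Under (c), equation \eqref{LS} has a unique local bounded solution supported in the free transport of $\operatorname{supp}W_0$, by contraction in $L^\infty$. Along each characteristic it evolves by unitary conjugation. Hence $0\le W\le1$ and the solution is global.

\begin{theorem}[Main Theorem]\label{main}
Assume (a)--(c). For every $T>0$ there are $C,\gamma>0$, depending only on $V,q,E_0,W_0,T$, such that
\[
\sup_{t\in[0,T]}\delta_N(t)\le C\big(\delta_N(0)+N^{-1}\big)^{\gamma}.
\]
\end{theorem}

The initial state need not be quasi-free or close to equilibrium, and nothing is assumed about its short-range correlations. The datum $W_0$ may be large and discontinuous, so sharp Fermi surfaces are allowed. For uncorrelated data the theorem reads as follows.

\begin{corollary}[Slater Determinants]\label{slater}
Let $W_0$ satisfy (c). Let $\Psi_N(0)$ be Slater determinants with uniformly bounded spatial densities and kinetic energy $O(N)$, whose expectations of $F_J$ tend to $\la J,W_0\ra$ for every $J$. Then $\delta_N(t)\to0$ locally uniformly in $t\ge0$.
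\end{corollary}

The exponent $\gamma$ from our proof is small and decreases with $T$, and we make no claim of optimality. We do not treat hard cores or external fields.

We now place the result among earlier work. For bosons, the dynamics of the dilute gas was derived by Erd\H os, Schlein, and Yau \cite{ESY}, with rates obtained later in, for example, \cite{Pi,BS,COS}. For fermions, the corresponding static theory is well developed. The scattering length was identified in the ground state energy in \cite{LSS} and in the pressure in \cite{Se}; see \cite{FGHP,GHNS} for refinements. The derivations of nonlinear fermionic dynamics in \cite{NS,Sp,BPS,FPS,CLS} concern instead the mean-field regime, where the interaction is weak and its range far exceeds the interparticle distance. Kinetic limits with short-range forces have been studied term by term at low density \cite{BCEP}, and at weak coupling in \cite{LS,FLMS,MNST}. We know of no earlier rigorous derivation of \eqref{LS}, with the scattering length or in the Born approximation. A basic obstacle is that the system undergoes about $N^{2/3}$ collisions, so one does not expect it to stay close in norm to a quasi-free state.

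Our scheme comes from X.~Chen and Holmer \cite{CH}, who obtained convergence rates for the cubic NLS in the energy space. They compare the BBGKY hierarchy with a nonlocal intermediate hierarchy, iterate the difference $\ln N$ times, and dispose of the last term with a crude a priori bound. A separate space-time estimate then removes the nonlocality. Their iteration builds on \cite{KM,TCNP,XC}. In our setting the Pauli principle supplies the a priori bound, and velocity averaging \cite{GLPS} takes the place of the space-time estimates.

Several other tools are borrowed. Correcting observables by the scattering solution is familiar from \cite{ESY,Pi}. Bounding an odd operator by its anticommutator is a standard device, used for the dilute Fermi gas in \cite{GHNS}. Fermionic Husimi functions are used as in \cite{FLS}. That free evolution drives clustering states to quasi-free ones is known from \cite{LR,HL}. We need, and prove, a version in operator norm that requires no clustering.

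\subsection{Outline of the Proof}

We work with the Husimi functions $m_N^{(k)}$ of $\Psi_N$, whose entries are bounded by one. The intermediate dynamics is the hierarchy obtained from \eqref{LS} by mollifying $\rho$ at a small scale.

In \S\ref{sec2} we show that $m_N^{(k)}$ solves this hierarchy, at a mesoscopic scale, up to a small error. First we replace $V_N$ by a soft interaction of strength $8\pi\mathfrak a\ep$. Assumption (b) allows very dense clusters of particles, so the usual correction by $w$ is too large. We therefore let the range of the correction shrink with the momentum of the outgoing particle. Then we show that a time average factorizes the resulting quartic operator, whatever the state.

In \S\ref{sec3} a collapsing estimate lets us change the mollification scale, so that $m_N^{(k)}$ and $W^{\otimes k}$ approximately solve the same hierarchy. We iterate their difference to logarithmic depth and obtain Theorem \ref{main}. The operator estimates are collected in the appendix.

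\section{Comparing the BBGKY Hierarchy and the Nonlocal Hierarchy}\label{sec2}

Fix $T$ and take $N$ large. Implicit constants may depend on $V,q,E_0,W_0,T$, while a letter $C$ in an exponent is absolute. We use the scales
\begin{equation}\label{scales}
\sigma\ll K_0=\sigma^A\ll R=K_0^A\ll\tau=R^A\ll\Lambda=\tau^2,\qquad\Lambda^A=\ep^{-1}.
\end{equation}
Here $A$ is a constant much larger than all exponents $C$ below, none of which depends on $A$. Thus $\sigma$ is a small power of $N$.

Let $a_\alpha(y)$ be the annihilation fields on Fock space and $a_\alpha(f)=\int\bar f a_\alpha$, so that $\|a_\alpha(f)\|=\|f\|_2$. We drop spin indices when they play no role, and $X^\#$ means $X$ or $X^*$. Write $H=H_0+\cV$ for the second quantization of $H_N$, and
\[
\mathsf U_sX=e^{isH_0}Xe^{-isH_0},\qquad \la X\ra_t=\la\Psi_N(t),X\Psi_N(t)\ra .
\]
By approximation we may assume $\Psi_N(0)\in H^2$, which justifies the commutator computations below. Since $V\ge0$, the energy density
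\[
e(t,y)=1+\|a(y)\Psi_N\|^2+\|\nabla a(y)\Psi_N\|^2+\int V_N(y-y')\|a(y)a(y')\Psi_N\|^2dy'
\]
satisfies $\int(e-1)\,dy\lesssim N$ for all $t$.

Fix a real radial $g\in C_c^\infty(\{|y|<1\})$ with $\|g\|_2=1$. For $z=(x,p)$ let
\[
g_z(y)=\sigma^{-3/2}g\Big(\frac{y-x/\ep}\sigma\Big)e^{ip\cdot y},\qquad \cW_{\alpha\beta}(z)=a_\beta(g_z)^*a_\alpha(g_z),
\]
and define $m_N^{(k)}(t,z_1,\dots,z_k)=\la\cW(z_1)\otimes\dots\otimes\cW(z_k)\ra_t$. Its entries are bounded by one, and $\la I,m_N^{(1)}\ra=1$. Differentiating $g_z$ gives
\begin{equation}\label{transport}
i[H_0,\cW]=-\ep\nabla_x\cdot(2p\cW+\mathcal R),\qquad\|\mathcal R(z)\|\lesssim\sigma^{-1}.
\end{equation}
The operator $G_J=(2\pi)^{-3}\int\tr(J\cW)\,dz$ equals $F_{\tilde J}$, where $\tilde J$ is the convolution of $J$ with a Schwartz function of integral one, of width $\ep\sigma$ in $x$ and $\sigma^{-1}$ in $p$. The trace norm of a Weyl operator on $\R^3$ is bounded by a constant times the $W^{7,1}$ norm of its symbol \cite[Chapter 9]{DS}. Hence
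\begin{equation}\label{weyl}
\|F_J\|\lesssim\|J\|_{W^{7,1}},\qquad\|F_J-G_J\|\lesssim\sigma^{-1}\|J\|_{W^{8,1}}.
\end{equation}

Choose $\chi_0,\chi\in C_c^\infty(\R^6;[0,1])$ with $\chi_0=1$ on $\operatorname{supp}W_0$, and $\chi=1$ on the support of $\chi_0(x-2tp,p)$ for all $t\in[0,T]$. Let $|p|\le P$ on $\operatorname{supp}\chi$. Fix a real radial Schwartz function $\eta$ with $\hat\eta(\xi)=1$ for $|\xi|\le1$ and $\hat\eta(\xi)=0$ for $|\xi|\ge2$, and put $\eta_\lambda=\lambda^{-3}\eta(\cdot/\lambda)$. For a weight $\zeta$ define
\begin{align*}
\rho^{\lambda,\zeta}(x)&=\int\eta_\lambda(x-x')\zeta(z')\cW(z')\frac{dz'}{(2\pi)^3},\\
B_j^{\lambda,\zeta}m^{(k+1)}&=ib_0\int\eta_\lambda(x_j-x_{k+1})\zeta(z_{k+1})\tr_{k+1}[\mathsf P_{j,k+1},m^{(k+1)}]\frac{dz_{k+1}}{(2\pi)^3}.
\end{align*}
Here $\mathsf P_{j,k+1}$ exchanges two spins, so that $\tr_2[\mathsf P_{1,2},W\otimes\rho]=[\rho,W]$. We omit $\zeta$ when $\zeta=\chi$. The nonlocal hierarchy is
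\begin{equation}\label{nonlocal}
\Big(\partial_t+2\sum_jp_j\cdot\nabla_{x_j}\Big)m^{(k)}=\sum_{j=1}^kB_j^{\lambda,\zeta}m^{(k+1)}.
\end{equation}

A \emph{test function} is a tensor-valued Schwartz function $\varphi(z_1,\dots,z_k)$ supported in $|p_j|\le P$. We pair it with $m^{(k)}$ by integrating and summing over entries, written $(\varphi,m^{(k)})$. With $|\varphi|$ the sum of the moduli of the entries, set
\[
[\varphi]_0=\|\varphi\|_{L^1}+\max_j\sup_{z_j}\int|\varphi|\prod_{l\ne j}dz_l,\qquad
[\varphi]_\mu=[\varphi]_0+\mu\max_\partial[\partial\varphi]_0,
\]
where $\partial$ runs over first order partial derivatives. If $\varphi$ depends on $t$, we include $\partial_t$ and take the supremum in $t$. The defect of \eqref{nonlocal} on $[t_0,t_1]\subset[0,T]$ is
\[
\cD^{\lambda,\zeta}(m;\varphi)=(\varphi,m^{(k)})\Big|_{t_0}^{t_1}-\int_{t_0}^{t_1}\Big\{\Big(\big(\partial_t+2\sum_jp_j\cdot\nabla_{x_j}\big)\varphi,m^{(k)}\Big)+\sum_j\big(\varphi,B_j^{\lambda,\zeta}m^{(k+1)}\big)\Big\}dt .
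\]

\begin{theorem}\label{thm2}
Let $\vartheta=\delta_N(0)+\sigma^{-1}$. For all $k\ge1$ and all test functions,
\begin{equation}\label{defect}
|\cD^{\ep R}(m_N;\varphi)|\le C^k\big(\sigma^{-1}[\varphi]_1+\vartheta[\varphi]_0\big).
\end{equation}
Moreover, for $0\le t\le T$,
\begin{equation}\label{tail}
\int(1-\chi)\tr m_N^{(1)}(t)\,dz\lesssim\vartheta .
\end{equation}
\end{theorem}
\begin{proof}
See \S\ref{sec23}.
\end{proof}

The proof rests on two propositions, for which we need the soft interaction. Call $u$ an \emph{$L$-bump} if $u=L^3v(L\,\cdot)$, with $v$ bounded by a fixed constant and supported in a fixed ball. Call it \emph{smooth} if the derivatives of $v$ also obey fixed bounds. Write $a[u](y)=\int u(y'-y)a(y')\,dy'$. Fix a real radial $\phi\in C_c^\infty$ with integral one, and let $\phi_L=L^3\phi(L\,\cdot)$.

For $K\ge1$ with $\ell_K=K^{-7/4}\gg\ep$, let $w_K$ be $w(\cdot/\ep)$ times a radial cutoff to $|y|\le\ell_K$. The scattering equation gives
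\begin{equation}\label{scatt}
(-2\Delta+V_N)w_K=V_N-b_0\ep\,U_K,
\end{equation}
where $U_K$ is a real radial smooth $\ell_K^{-1}$-bump. Integrating \eqref{scatt} shows that $\int U_K=1$. Put $u_1=\phi_{K_0}$, $u_2=\phi_{K_0^3}$, $u_3=U_{K_0}$, and
\begin{align*}
T_\alpha(h)&=\sum_\kappa\int\bar h(y)\,a_\kappa[u_1](y)^*a_\kappa[u_2](y)\,a_\alpha[u_3](y)\,dy,\\
\cQ_{\alpha\beta}(z)&=-ib_0\big(a_\beta(g_z)^*T_\alpha(g_z)-T_\beta(g_z)^*a_\alpha(g_z)\big).
\end{align*}
Let $M=\cW(z_1)\otimes\dots\otimes\cW(z_k)$, and let $M_j$ be the same product with $\cQ(z_j)$ in the $j$th place. Let $\mathbb B_j$ be the ball of radius $2\sigma$ about $x_j/\ep$.

\begin{proposition}[scattering length]\label{prop1}
Suppose that $|p_j|\le P$ and $|x_j-x_l|\ge5\ep\sigma$ for $j\ne l$. There is a time-independent $M'$ such that, entry by entry,
\begin{multline*}
|\la M'\ra_t|+\Big|\ep\partial_t\la M-M'\ra_t-\la i[H_0,M]\ra_t-\ep\sum_j\la M_j\ra_t\Big|\\
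\lesssim k^2\ep\,\sigma^CK_0^{-1/8}\sum_j\int_{\mathbb B_j}e(t,y)\,dy .
\end{multline*}
\end{proposition}
\begin{proof}
See \S\ref{sec21}.
\end{proof}

For $i=2,3$ let $\varrho_i(p)$ be the Fourier transform of $(u_1*u_i)(y)/(g*g)(y/\sigma)$. This quotient is a real even smooth $K_0$-bump. So $\varrho_i$ is real and bounded, $\|\varrho_i\|_{L^1}\lesssim K_0^3$, and $\varrho_i=1+O(K_0^{-2})$ on $|p|\le P$. For an operator $X$ with translates $X_y$, define
\[
\Av X=\frac1\tau\int_0^\tau\!\!\int\eta_\Lambda(y)\,\mathsf U_sX_y\,dy\,ds .
\]

\begin{proposition}[factorization]\label{prop2}
Let $\cZ(z)=\cQ(z)-ib_0[\rho^{\ep R,\varrho_3}(x),\cW(z)]$, where in each entry the operator from $\rho$ is written on the right. Then $\|\Av\cZ(z)\|\lesssim\sigma^{-1}$ for $|p|\le P$.
\end{proposition}
\begin{proof}
See \S\ref{sec22}.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}\label{sec21}

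For a ball $\mathbb B$ define the local energy norm
\[
\|\Phi\|_{\mathbb B}^2=\|\Phi\|^2+\int_{\mathbb B}\Big(\|a(y)\Phi\|^2+\|\nabla a(y)\Phi\|^2+\int V_N(y-y')\|a(y)a(y')\Phi\|^2dy'\Big)dy .
\]
It does not increase under $a(f)$ with $\|f\|_2\le1$, nor under an entry of $\cW(z_l)$ supported away from $\mathbb B$. Fix $j$, and write $\mathbb B=\mathbb B_j$ and $h=g_{z_j}$. All derivatives of $h$ are bounded. We write $X=O(r)$ if
\[
|\la\Phi,X\Xi\ra|\lesssim\sigma^Cr\|\Phi\|_{\mathbb B}\|\Xi\|_{\mathbb B}\quad\text{for all }\Phi,\Xi .
\]
Norms $L^2_y$ are taken over the concentric ball of radius $3\sigma/2$.

\subsubsection{The correction}
Let $P_y[u]=a(y)a[u](y)$. Since $\|V_N\|_1\lesssim\ep$, Cauchy--Schwarz gives $\|P_y[V_N]\Xi\|_{L^2_y}\lesssim\ep^{1/2}\|\Xi\|_{\mathbb B}$. As $V_N$ has range $O(\ep)$,
\[
S(h):=[a(h),\cV]=\iint\bar h(y')V_N(y-y')a(y)^*a(y)a(y')=\int\bar h(y)a(y)^*P_y[V_N]\,dy+O(\ep^{3/2}).
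\]
Let $K$ run over $K_0,2K_0,\dots,K_1$, where $K_1\sim\ep^{-5/9}$. Then $\ell_K\gtrsim\ep^{35/36}\gg\ep$. Put $\theta_{K_0}=\phi_{K_0}$, and $\theta_K=\phi_K-\phi_{K/2}$ for $K>K_0$. With $\Gamma_K(y)=\bar h(y)a[\theta_K](y)^*$, estimate \eqref{smear} gives
\begin{equation}\label{Ssplit}
S(h)=\sum_K\int\Gamma_K(y)P_y[V_N]\,dy+O(\ep^{1/2}K_1^{-1}),
\end{equation}
and the error is $O(\ep^{19/18})$. Our correction is
\[
D(h)=\sum_KD_K,\qquad D_K=\int\Gamma_K(y)P_y[w_K]\,dy .
\]
We have $|\nabla^nw_K(y)|\lesssim\ep(\ep+|y|)^{-1-n}$. Hence
\begin{equation}\label{wdec}
w_K=\sum_{\ell_K^{-1}\lesssim L\lesssim\ep^{-1}}\ep L^{-2}v_L,\qquad\|w_K\|_2\lesssim\ep\ell_K^{1/2},
\end{equation}
with dyadic $L$ and smooth $L$-bumps $v_L$. By Lemma \ref{pauli} with $n=2$,
\begin{equation}\label{pairs}
\ell_K^{-3/2}\|P_y[w_K]\Xi\|_{L_y^2}+\ell_K^{-1/2}\|P_y[\nabla w_K]\Xi\|_{L_y^2}+\ell_K^{1/2}\|P_y[\ep U_K]\Xi\|_{L_y^2}\lesssim\ep\|\Xi\|_{\mathbb B}.
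\end{equation}
In particular
\begin{equation}\label{Dsmall}
D(h)=O(\ep K_0^{-1}).
\end{equation}

We will also separate variables in $\theta_K(y'-y)$. Let $y$ range over a ball of radius $O(1/K)$. A Fourier series in $y'$, times a cutoff, gives
\begin{equation}\label{sep}
\theta_K(y'-y)=K^{3/2}\sum_{n\in\mathbb Z^3}f_n(y')\theta^n(y),\qquad\|f_n\|_2\le1,\qquad|\nabla^i\theta^n|\lesssim\la n\ra^{-4}K^i,
\end{equation}
with $f_n$ supported within $O(1/K)$ of that ball.

\subsubsection{The commutator with $H$}
We claim that
\begin{equation}\label{Dcomm}
[D(h),H]=S(h)-\ep b_0T(h)+O(\ep K_0^{-1/8}).
\end{equation}
Let $\cV_y=\int V_N(y-y'')a(y'')^*a(y'')\,dy''$. We use
\begin{align*}
[a(y)a(y'),H]&=\big(-\Delta_y-\Delta_{y'}+V_N(y-y')+\cV_y+\cV_{y'}\big)a(y)a(y'),\\
[a(y)^*,H]&=\Delta a(y)^*-a(y)^*\cV_y .
\end{align*}
Together with \eqref{scatt}, these give
\[
[D_K,H]=\int\Gamma_K(y)P_y[V_N-b_0\ep U_K]\,dy+\mathrm I+\mathrm{II}+\mathrm{III},
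\]
where
\begin{align*}
\mathrm I&=\int\Big\{2\nabla\Gamma_K\cdot P_y[\nabla w_K]-\big(2\nabla\bar h\cdot\nabla a[\theta_K]^*+\Delta\bar h\,a[\theta_K]^*\big)P_y[w_K]\Big\}dy,\\
\mathrm{II}&=\iint\Gamma_K(y)w_K(y'-y)(\cV_y+\cV_{y'})a(y)a(y')\,dy\,dy',\\
\mathrm{III}&=-\int a(y')^*\cV_{y'}\Pi_{y'}\,dy',\qquad\Pi_{y'}=\int\theta_K(y'-y)\bar h(y)P_y[w_K]\,dy .
\end{align*}

By \eqref{pairs}, $\mathrm I=O(\ep\ell_K^{1/2})$. After reordering the fields,
\[
\mathrm{II}=\iint V_N(y-y'')\,a(y'')^*\,\mathcal B_y\,a(y'')a(y)\,dy\,dy'' .
\]
Here $\mathcal B_y$ is a signed sum of $\Gamma_K(y)a[w_K](y)$ and $\int w_K(y-y')\Gamma_K(y')a(y')\,dy'$. Both have norm $\lesssim K^{3/2}\|w_K\|_2$; for the second we use \eqref{sep} and $\ell_K\le1/K$. So $\mathrm{II}=O(\ep^{3/2}K^{5/8})$.

For III, Cauchy--Schwarz gives
\[
|\la\Phi,\mathrm{III}\,\Xi\ra|\lesssim\ep^{1/2}\|\Phi\|_{\mathbb B}\sup_{|r|\lesssim\ep}\|\Pi_{y'}a(y'+r)\Xi\|_{L^2_{y'}}.
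\]
Insert \eqref{wdec}, and apply Lemma \ref{pairlemma} and then Lemma \ref{pauli} with $n=3$. Each $L$ contributes $\ep L^{-2}L^2\|\Xi\|_{\mathbb B}$ to the last norm. So $\mathrm{III}=O(\ep^{3/2}\ln N)$.

It remains to treat the terms with $U_K$. For $K>K_0$ the bump $\theta_K$ has mean zero, so by \eqref{smear} and \eqref{pairs} the term is $O(K^{-1}\ep\ell_K^{-1/2})=O(\ep K^{-1/8})$. For $K=K_0$ we replace $a(y)$ by $a[u_2](y)$ in $P_y$ and obtain $-\ep b_0T(h)$. This costs $O(\ep\|u_3\|_2K_0^{-3})=O(\ep K_0^{-3/8})$. Since $K_1^{5/8}\lesssim\ep^{-25/72}$, summing over $K$ and using \eqref{Ssplit} proves \eqref{Dcomm}.

\subsubsection{The correction next to another field}
For any $l$, possibly equal to $j$, let $y$ range over the ball of radius $3\sigma/2$ about $x_l/\ep$. We claim that
\begin{equation}\label{cross}
\|D(h)^\#a(y)\Phi\|_{L^2_y}+\|a(y)D(h)\Phi\|_{L^2_y}\lesssim\sigma^C\ep^{3/5}\big(\|\Phi\|_{\mathbb B_j}+\|\Phi\|_{\mathbb B_l}\big).
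\end{equation}
Let $D_{K,L}$ be the part of $D_K$ coming from $v_L$ in \eqref{wdec}. Split it as $\sum_cX_c$ by a smooth partition of unity in the integration variable, indexed by $c\in K^{-1}\mathbb Z^3$. There are $O(\sigma^3K^3)$ terms. By \eqref{sep},
\[
X_c=\ep L^{-2}K^{-3/2}\sum_n\la n\ra^{-4}a(f_n)^*\Pi_n,
\]
where each $\Pi_n$ is a pair operator at $c$ as in Lemma \ref{pairlemma}. That lemma gives, for any vector $\Phi'$,
\[
\|X_c^\#\Phi'\|\lesssim\ep L^{-2}K^{-3/2}\big(\mathcal P(c;\Phi')+(KL)^{3/2}\|\Phi'\|\big).
\]
The operator $X_c$ is odd and involves only fields within $O(1/K)$ of $c$. By \eqref{odd} these bounds add in squares, and so
\[
\|D_{K,L}^\#\Phi'\|\lesssim\ep L^{-2}\sum_n\la n\ra^{-7}\big\|a[v_n](y')a[v_n'](y')\Phi'\big\|_{L^2_{y'}}+\sigma^{3/2}\ep K^{3/2}L^{-1/2}\|\Phi'\|,
\]
with the $L$-bumps $v_n,v_n'$ of Lemma \ref{pairlemma}. Take $\Phi'=a(y)\Phi$ and use Lemma \ref{pauli} with $n=3$ at fixed $y-y'$. The $L^2_y$ norm is at most $\sigma^C\ep K^{5/8}$ times the local norms of $\Phi$. Summing over $K$ and $L$ bounds the first term of \eqref{cross}. The second follows, because $\{a(y),D_K\}=\Pi_y$ is controlled by \eqref{pairs}.

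\subsubsection{Conclusion}
Write an entry of $\cW(z_j)$ as $a(h')^*a(h)$, where $h,h'$ are the packet $g_{z_j}$ with two spin indices. Let
\[
\cW'(z_j)=a(h')^*D(h)+D(h')^*a(h).
\]
Define $M'$ as the sum over $j$ of the products $M$ with $\cW'(z_j)$ in the $j$th place. Factors belonging to different $j$ are even and have disjoint supports, so they commute. Then \eqref{Dsmall} bounds $\la M'\ra_t$.

We have $\ep\partial_t\la X\ra_t=-i\la[X,H]\ra_t$. In $[M-M',H]$, the terms where the commutator falls on $D^\#$ combine with $[M,\cV]$. By \eqref{Dcomm} they produce $\ep\sum_jM_j$, up to an admissible error. Each other term contains one factor $D^\#$ and the commutator of $H$ with one of the remaining fields. The part from $H_0$ is bounded by \eqref{Dsmall}. Up to adjoints, the part from $\cV$ has the form
\[
\la D\Phi,S\Xi\ra\quad\text{or}\quad\la D^*\Phi,S\Xi\ra .
\]
The second form occurs only when $D$ and $S$ belong to different balls, and then $D^*$ anticommutes with the fields in $S$. The local norms of $\Phi$ and $\Xi$ on the two balls involved are bounded by those of $\Psi_N$. Cauchy--Schwarz and \eqref{cross} bound these terms by $\sigma^C\ep^{1/2+3/5}$ times the local energies. This proves Proposition \ref{prop1}. \qed

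\subsection{Proof of Proposition \ref{prop2}}\label{sec22}

We may take $x=0$. Consider
\[
Q=a(f_1)^*a(f_2)^*a(f_3)a(f_4),
\]
where the $f_i$ are supported in $|y|\le2\sigma$ and their Schwartz norms are $\lesssim K_0^C$. Let $\mathsf DQ$ be the average of $Q$, with weight $\eta_R$, over simultaneous translations of $f_2$ and $f_3$. Define $\mathsf EQ$ in the same way with $f_2$ and $f_4$. In the momenta $k_i$ of the four fields, $\mathsf D$ and $\mathsf E$ multiply by $\hat\eta(R(k_2-k_3))$ and $\hat\eta(R(k_2-k_4))$. We claim that
\begin{equation}\label{wick}
\|\Av(Q-\mathsf DQ-\mathsf EQ)\|\lesssim K_0^CR^{-3/2}+R^C\tau^{-1/8}.
\end{equation}
Write $1-\mathsf D-\mathsf E=(1-\mathsf D)(1-\mathsf E)-\mathsf{DE}$.

The operator $\mathsf{DE}Q$ is $a(f_1)^*$ times an average of cubic monomials with fields near $y+y'$, $y$ and $y'$. Two such monomials anticommute, except on a set of parameters of weight $O(\sigma^3R^{-3})$. By \eqref{odd}, $\|\mathsf{DE}Q\|\lesssim K_0^CR^{-3/2}$.

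For the other part let $\kappa=1/(100R)$. Decompose each $f_i$ by a smooth partition of unity into pieces with Fourier support in balls $B(c_i,\kappa)$. A quadruple of pieces contributes to $\Av(1-\mathsf D)(1-\mathsf E)Q$ only if
\[
|c_2-c_3|\ge98\kappa,\qquad|c_2-c_4|\ge98\kappa,\qquad|c_1+c_2-c_3-c_4|\le5\kappa .
\]
The last condition comes from the factor $\eta_\Lambda$ in $\Av$. These imply $|c_1-c_3|,|c_1-c_4|\ge93\kappa$. If $|c_1-c_2|\ge10\kappa$, then $c_1$ is at distance at least $10\kappa$ from the other three centers. Otherwise $|c_3-c_4|\ge181\kappa$, and $c_3$ has this property. In both cases Lemma \ref{ergodic} applies to each translated monomial. Summing over pieces and integrating over translations costs $R^C$. This proves \eqref{wick}.

Now $a_\beta(g_z)^*T_\alpha(g_z)$ is an integral of such $Q$. In $\mathsf DQ$ and $\mathsf EQ$ we meet the operators
\[
\int\eta_R(y'-y)\,a_\kappa[u_1](y')^*a_{\kappa'}[u_i](y')\,dy',\qquad|y|\le\sigma,\quad i=2,3 .
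\]
Each differs from $\rho^{\ep R,\varrho_i}_{\kappa'\kappa}(0)$ by at most $K_0^C/R$ in norm. Indeed, both are $\eta_R$-averages of translates of one-body operators with smooth compactly supported kernels, namely
\[
u_1(r)u_i(r')\qquad\text{and}\qquad\check\varrho_i(r-r')\,\sigma^{-3}g(r/\sigma)g(r'/\sigma).
\]
By the choice of $\varrho_i$, these kernels have the same integral over simultaneous translations of $r$ and $r'$. Their difference is therefore a divergence $(\nabla_r+\nabla_{r'})\cdot$ of a kernel of the same kind, and we move the derivative onto $\eta_R$.

Commuting $\rho^{\ep R,\varrho_i}$ with a field supported in $|y|\le2\sigma$ costs $K_0^CR^{-3}$. The remaining annihilator is $a(u_3*g_z)$ or $a(u_2*g_z)$. Since $u_2,u_3$ are even and have integral one, it differs from $a(g_z)$ by $O(K_0^{-7/2})$, while $\|\rho^{\ep R,\varrho_i}\|\lesssim K_0^3$. By \eqref{scales}, we conclude that
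\[
a_\beta(g_z)^*T_\alpha(g_z)-\cW_{\alpha\beta}\tr\rho^{\ep R,\varrho_2}+\sum_\kappa\cW_{\kappa\beta}\,\rho^{\ep R,\varrho_3}_{\alpha\kappa}
\]
has an average $\Av$ of norm $O(\sigma^{-1})$. Subtract the adjoint of this expression with $\alpha$ and $\beta$ exchanged. The terms with $\tr\rho^{\ep R,\varrho_2}$ cancel, up to a commutator already estimated, and Proposition \ref{prop2} follows. \qed

\subsection{Proof of Theorem \ref{thm2}}\label{sec23}

Let $\mathcal O$ be the set where $|x_j-x_l|<5\ep\sigma$ for some $j\ne l$. For $F\in L^1(\R^3)$ put $G(x)=(|F|*e(t))(x/\ep)$. Then $G$ is the sum of a function in $L^\infty$ and a function in $L^1$, both of norm $\lesssim\|F\|_1$. Therefore
\begin{equation}\label{schur}
\int|\varphi|\,G(x_i)\lesssim\|F\|_1[\varphi]_0,\qquad\int_{\mathcal O}|\varphi|\,G(x_i)\lesssim k^2\ep\sigma\|F\|_1[\varphi]_1 .
\end{equation}
For the second bound choose $l\ne i$ in the close pair, and use
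\[
\int_{|x_l-x_j|<r}|\varphi|\,dx_l\le2r\int|\nabla_{x_l}\varphi|\,dx_l .
\]
Below, an error is \emph{negligible} if it is at most $C^k\sigma^{-1}[\varphi]_1$.

We compute $\partial_t(\varphi,m_N^{(k)})$. For the part from $H_0$ we use \eqref{transport}. For the part from $\cV$ we use Proposition \ref{prop1} outside $\mathcal O$, integrating the term $M'$ by parts in time. On $\mathcal O$ we use Lemma \ref{crude} and $\|\cQ\|\lesssim K_0^C$; by \eqref{schur} this region contributes at most $C^kK_0^C\ep^{1/2}[\varphi]_1$. Hence, up to a negligible error, $m_N$ satisfies the weak form of \eqref{nonlocal} with right side $\sum_j\la M_j\ra_t$.

Next we show that the term with $\cZ(z_j)$ in place of $\cQ(z_j)$ is negligible. Note that $\|\cZ\|\lesssim K_0^C$. We make four replacements.
\begin{enumerate}
\item Convolve every factor in its variable $x_l$ with $\eta_{\ep\Lambda}$, and call the product $\bar M$. This costs $C^kK_0^C\ep\Lambda[\varphi]_1$.
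\item For $0\le s\le\tau$, replace $\la\bar M\ra_t$ by $\la\bar M\ra_{t+\ep s}$ in the time integral. This costs $C^kK_0^C\ep\tau[\varphi]_1$.
\item Replace $\la\bar M\ra_{t+\ep s}$ by $\la\mathsf U_s\bar M\ra_t$. The difference is
\[
\int_0^s\la i[\cV,\mathsf U_{s-s'}\bar M]\ra_{t+\ep s'}\,ds'.
\]
The freely evolved wave functions satisfy $\|f^*\|_1\lesssim\tau^C$ in the notation of Lemma \ref{crude}. That lemma and \eqref{schur} bound the cost by $C^k\tau^C\ep^{1/2}[\varphi]_0$.
\item Remove $\mathsf U_s$ from the convolved factors $\cW$. By \eqref{transport} this costs $C^kK_0^C\tau\Lambda^{-1}[\varphi]_0$.
\end{enumerate}
After averaging in $s$, the $j$th factor is $\Av\cZ(z_j)$, and Proposition \ref{prop2} applies. Finally we move $\rho^{\ep R,\varrho_3}(x_j)$ to the right end of the product, at cost $C^kK_0^CR^{-3}[\varphi]_0$. We have proved
\begin{equation}\label{defect0}
|\cD^{\ep R,\varrho_3}(m_N;\varphi)|\le C^k\sigma^{-1}[\varphi]_1 .
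\end{equation}

Take $k=1$ and $\varphi=\chi_0(x-2tp,p)I$ in \eqref{defect0}. The collision term vanishes, being the trace of a commutator. By \eqref{weyl}, $\la\chi_0I,m_N^{(1)}(0)\ra\ge1-C\vartheta$. Since $\la I,m_N^{(1)}\ra=1$, we obtain \eqref{tail}.

It remains to replace $\varrho_3$ by $\chi$. Write $\varrho_3-\chi=\varrho_3(1-\chi)+(\varrho_3-1)\chi$. The second term is $O(K_0^{-2})\chi$ and is negligible. Consider the first. If $|x_{k+1}-x_l|>2\ep\sigma$ for all $l\le k$, then $a(g_{z_{k+1}})$ commutes with the other factors. So every entry of $m_N^{(k+1)}$ is at most $\tr m_N^{(1)}(z_{k+1})$ in modulus, and by \eqref{tail} this region contributes $O(k\vartheta[\varphi]_0)$. The complementary region contributes $O(k^2K_0^CR^{-3}[\varphi]_0)$. This proves \eqref{defect}. \qed

\section{Comparing the Nonlocal Hierarchy and the Landau--Silin Equation}\label{sec3}

We may assume that $\vartheta$ is small, since $\delta_N(t)\lesssim1$ by \eqref{weyl}. We first change the mollification scale and then iterate the difference hierarchy.

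\subsection{The Collapsing Estimate}

\begin{proposition}\label{collapse}
Let $\mu=2^n\ep R\le1$ with $n\ge0$, and let $\rho$ be the density in \eqref{LS}. Then
\begin{align*}
\|(\rho^{\ep R}-\rho^\mu)(x)\Psi_N(t)\|_{L^2([0,T]\times\R^3)}&\lesssim\mu^{1/8}+\sigma^{-1/8}\ln N,\\
\|\rho-\eta_\mu*\rho\|_{L^2([0,T]\times\R^3)}&\lesssim\mu^{1/8}.
\end{align*}
\end{proposition}

\begin{proof}
Fix $\lambda\le1$, and put
\[
k_\lambda=(\eta_\lambda-\eta_{2\lambda})*(\eta_\lambda-\eta_{2\lambda}),\qquad\theta=\max(\lambda,\sigma^{-1})^{1/2},\qquad s_0=\lambda/\theta\le\theta .
\]
The function $\varphi_0(x,p)=\int_0^{s_0}(1-s/s_0)k_\lambda(x+2sp)\,ds$ satisfies
\begin{equation}\label{normalform}
k_\lambda(x)=-2p\cdot\nabla_x\varphi_0+\frac1{s_0}\int_0^{s_0}k_\lambda(x+2sp)\,ds .
\end{equation}
Let $u(t,z)$ be the matrix of vectors $\chi(z)\cW_{\alpha\beta}(z)\Psi_N(t)$. Then
\[
\la u(z_1),u(z_2)\ra=\chi(z_1)\chi(z_2)\tr\big(\mathsf P_{1,2}m_N^{(2)}\big),
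\]
and
\[
\|(\rho^\lambda-\rho^{2\lambda})\Psi_N\|_{L^2_{t,x}}^2=(2\pi)^{-6}\int_0^T\!\!\iint k_\lambda(x_1-x_2)\la u(z_1),u(z_2)\ra .
\]
We insert \eqref{normalform} at $z_1-z_2$.

For the first term, apply \eqref{defect} to $\varphi=\chi(z_1)\chi(z_2)\varphi_0(z_1-z_2)\mathsf P_{1,2}$. We have $[\varphi]_0\lesssim s_0$ and $[\varphi]_1\lesssim s_0/\lambda$. The boundary terms, the collision terms, and the terms where the transport operator hits $\chi$ are all $O(s_0)$. So the first term contributes $O(s_0+\sigma^{-1}\theta^{-1})=O(\theta)$.

For the second term, use Plancherel's theorem in $x$. On the support of $\hat k_\lambda$ we have $|\xi|\sim\lambda^{-1}$, and there
\[
\sup_{p_1}\int_{|p_2|\le P}\Big|\frac1{s_0}\int_0^{s_0}e^{2is\xi\cdot(p_1-p_2)}ds\Big|\,dp_2\lesssim(s_0|\xi|)^{-1/2}\lesssim\theta^{1/2}.
\]
Since $\|u(t)\|_{L^2_z}\lesssim1$, Schur's test bounds this term by $\theta^{1/2}$. Hence
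\[
\|(\rho^\lambda-\rho^{2\lambda})\Psi_N\|_{L^2_{t,x}}\lesssim\max(\lambda,\sigma^{-1})^{1/8},
\]
and summing over dyadic $\lambda$ gives the first estimate.

The function $W\otimes W$ solves a transport equation with a bounded right side and no defect, and $\chi W=W$. The same argument with $u=W$ and $\theta=\lambda^{1/2}$ gives the second estimate.
\end{proof}

\subsection{Iterating the Difference Hierarchy / Proof of Theorem \ref{main}}

Choose $\mu=2^n\ep R$ within a factor two of $\vartheta^{1/18}$, and put $\cE=\vartheta^{1/144}$. Let
\[
\omega^{(k)}=m_N^{(k)}-W^{\otimes k},\qquad d_k(t)=\sup_{[\varphi]_\mu\le1}|(\varphi,\omega^{(k)}(t))| .
\]
The Pauli principle gives the crude bound
\begin{equation}\label{apriori}
d_k(t)\le2\qquad\text{for all }k\text{ and }t .
\end{equation}

In $B_j^\lambda m_N^{(k+1)}$ the density $\rho^\lambda(x_j)$ acts directly on $\Psi_N$, and the other factors have norm at most one. Also, the marginal of $|\varphi|$ in $x_j$ has $L^2$ norm $\lesssim[\varphi]_0$. So Proposition \ref{collapse} lets us replace $\ep R$ by $\mu$ in \eqref{defect}. It also bounds the defect of $W^{\otimes k}$ at scale $\mu$. As $\sigma^{-1}\le\vartheta$, we obtain
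\begin{equation}\label{diff}
|\cD^\mu(\omega;\varphi)|\le C^k\cE\,[\varphi]_\mu .
\end{equation}

To estimate $d_k(0)$, replace the factors $\cW(z_j)$ by $W_0(z_j)$ one at a time, starting from the right. At the $j$th step, mollify $\varphi$ in $z_j$ at a scale $\nu$. By \eqref{delta} and \eqref{weyl}, each step costs $O(\nu\mu^{-1}+\vartheta\nu^{-8})[\varphi]_\mu$. Taking $\nu=\vartheta^{1/9}$ gives $d_k(0)\lesssim k\cE$.

The transpose of $B_j^\mu$ multiplies a test function by $\eta_\mu(x_j-x_{k+1})\chi(z_{k+1})$, and turns each entry into at most $2q$ entries. From the definition of $[\,\cdot\,]_\mu$, it is therefore bounded in that norm, uniformly in $j$, $k$ and $\mu$. Free transport for a time at most one increases $[\varphi]_\mu$ by at most a factor $3$. We apply \eqref{diff} to freely transported test functions and find, for $0\le t-t_0\le1$,
\begin{equation}\label{duhamel}
d_k(t)\le3d_k(t_0)+Z^k\cE+C_1k\int_{t_0}^td_{k+1}(s)\,ds .
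\end{equation}
Here $C_1\ge1$ and $Z\ge2$ are independent of $k$ and $N$. Enlarging $Z$, we also have $d_k(0)\le Z^k\cE$.

Let $t_*=(2eZC_1)^{-1}$. Suppose that $d_k(t_0)\le Z^k\cE'$ for all $k$, where $\cE\le\cE'<1$. Iterate \eqref{duhamel} $\ell_c=\lceil\ln(1/\cE')\rceil$ times, and use \eqref{apriori} on the last term. For $t_0\le t\le t_0+t_*$,
\begin{align*}
d_k(t)&\le\sum_{n<\ell_c}\binom{k+n-1}n(C_1t_*)^n\,4Z^{k+n}\cE'+2\binom{k+\ell_c-1}{\ell_c}(C_1t_*)^{\ell_c}\\
&\le4(2Z)^k\cE'\sum_{n\ge0}e^{-n}+2^{k+1}e^{-\ell_c}\le9(2Z)^k\cE'.
\end{align*}
The geometric mean with \eqref{apriori} gives $d_k(t)\le Z^k(18\cE')^{1/2}$. This has the form of our hypothesis, so we can repeat the argument $n_T=\lceil T/t_*\rceil$ times. For small $\vartheta$ we get
\begin{equation}\label{final}
\sup_{t\in[0,T]}d_k(t)\le18Z^k\cE^{2^{-n_T}}.
\end{equation}

Now let $\|J\|_{W^{8,1}}\le1$, so that $J$ and $\nabla J$ are bounded in $L^1\cap L^\infty$. Expanding the square gives
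\[
\big\|\big(G_{\chi J}-\la J,W(t)\ra\big)\Psi_N(t)\big\|^2\lesssim d_1(t)+d_2(t).
\]
Since $\|\cW_{\alpha\beta}\Psi_N\|^2\le\tr m_N^{(1)}$, Cauchy--Schwarz and \eqref{tail} give $\|G_{(1-\chi)J}\Psi_N\|^2\lesssim\vartheta$. Together with \eqref{weyl} and \eqref{final}, these show that $\delta_N(t)\lesssim\vartheta^{\gamma'}$ for some $\gamma'>0$. As $\sigma$ is a fixed power of $N$, Theorem \ref{main} follows. \qed

\subsection{Proof of Corollary \ref{slater}}

The exchange energy of a Slater determinant is nonpositive when $V\ge0$. So the potential energy is $O(\|V_N\|_1N)$, and (b) holds. The variance of $F_J$ is at most $N^{-2}\|\mathrm{Op}(J)\|_{HS}^2\lesssim N^{-1}\|J\|_2^2$. By \eqref{weyl}, the positive matrix measures $m_N^{(1)}(0)$ converge weakly to $W_0$, and they have the same total trace. The convergence is then uniform over bounded sets of Lipschitz functions, such as the unit ball of $W^{8,1}$. Thus $\delta_N(0)\to0$, and Theorem \ref{main} applies. \qed

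\appendix
\section{Auxiliary Estimates}

\subsection{Consequences of the Pauli Principle}

For any bounded operator $X$,
\begin{equation}\label{odd}
\|X\Phi\|^2+\|X^*\Phi\|^2=\la\Phi,\{X^*,X\}\Phi\ra .
\end{equation}
Odd polynomials in fields with disjoint supports anticommute. Hence, if $X=\sum_cX_c$ with odd $X_c$ whose supports have bounded overlap, then \eqref{odd} is $\lesssim\sum_c(\|X_c\Phi\|^2+\|X_c^*\Phi\|^2)$.

Let $u$ be an $L$-bump with $L\ge1$. Let $\Omega$ be a ball, and let $\Omega^+$ be a neighborhood of it of sufficiently large fixed width. The bound $\|a(f)\|=\|f\|_2$ and the fundamental theorem of calculus give
\begin{equation}\label{smear}
\|a[u](y)\|\lesssim L^{3/2},\qquad\Big\|\Big(a[u](y)-a(y){\textstyle\int}u\Big)\Phi\Big\|_{L^2_y(\Omega)}\lesssim L^{-1}\|\Phi\|_{\Omega^+}.
\end{equation}

\begin{lemma}\label{pauli}
Let $n\in\{2,3\}$, $r\in\R^3$, and let $v_1,\dots,v_{n-1}$ be $L$-bumps. Then
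\[
\big\|a[v_1](y)\cdots a[v_{n-1}](y)\,a(y+r)\Phi\big\|_{L^2_y(\Omega)}\lesssim L^{\frac32(n-1)-1}\big(\|\Phi\|_{\Omega^+}+\|\Phi\|_{\Omega^++r}\big).
\]
\end{lemma}
\begin{proof}
Replace $a(y+r)$ by $a[\phi_L](y+r)$, and then each $v_i$ by $\phi_L\int v_i$. Next replace $\phi_L$ by $\phi_{L/2}$ in one factor after another, and continue down to scale one. Annihilators anticommute, so at each step we may let the difference act first. We use the second bound of \eqref{smear} on it, and the first bound on the other factors. A step at scale $L'$ costs $(L')^{\frac32(n-1)-1}$, and the exponent is positive. The product left at the end is bounded by $\|a(y)\Phi\|_{L^2(\Omega^+)}$.
\end{proof}

\begin{lemma}\label{pairlemma}
Let $1\le K\lesssim L$. Let $v$ be a smooth $L$-bump, $\zeta$ a smooth $K$-bump, and $\Pi=\int\zeta(y-c)a(y)a[v](y)\,dy$. There are $L$-bumps $v_n,v_n'$, $n\in\mathbb Z^6$, depending only on $L$, such that
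\begin{gather*}
\|\Pi\Phi\|\lesssim\mathcal P(c;\Phi):=\sum_n\la n\ra^{-7}K^3\int_{|y-c|\lesssim1/K}\|a[v_n](y)a[v_n'](y)\Phi\|\,dy,\\
\|\Pi^*\Phi\|\lesssim\mathcal P(c;\Phi)+(KL)^{3/2}\|\Phi\| .
\end{gather*}
\end{lemma}
\begin{proof}
Insert $1=\int\phi_L(y-Y)\,dY$ in the kernel $\zeta(y-c)v(y'-y)$ of $\Pi$. For fixed $Y$, the kernel is $K^3L^6$ times a function of $(L(y-Y),L(y'-Y))$ with fixed support and bounded derivatives. It vanishes unless $|Y-c|\lesssim1/K$. Expanding this function in a Fourier series, times a product of cutoffs, gives the first bound.

For a pair operator with kernel $k$, the anticommutation relations show that $[\Pi,\Pi^*]$ is a constant of size $O(\|k\|_2^2)$ minus a nonnegative one-body operator. Here $\|k\|_2^2\lesssim K^3L^3$, which gives the second bound.
\end{proof}

\begin{lemma}\label{crude}
Let $X$ be a product of $n$ operators $a(f_i)^\#$ with $\|f_i\|_2,\|f_i\|_\infty\le1$. With $f^*(y)=\sup_{|y'-y|\le1}|f(y')|$,
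\[
|\la[\cV,X]\ra_t|\lesssim n^3\ep^{1/2}\sum_i\int f_i^*(y)e(t,y)\,dy .
\]
\end{lemma}
\begin{proof}
Up to conjugation, each term of the commutator is $\la\Phi,S(f_i)\Xi\ra$, where $\Phi$ and $\Xi$ are products of the other factors or their adjoints applied to $\Psi_N$. It is bounded by
\[
\iint|f_i(y')|V_N(y-y')\,\|a(y)\Phi\|\,\|a(y)a(y')\Xi\| .
\]
The anticommutation relations give $\|a(y)\Phi\|\le\|a(y)\Psi_N\|+n$ and
\[
\|a(y)a(y')\Xi\|\le\|a(y)a(y')\Psi_N\|+n\|a(y)\Psi_N\|+n\|a(y')\Psi_N\|+n^2 .
\]
Now use Cauchy--Schwarz and $\|V_N\|_1\lesssim\ep$.
\end{proof}

\subsection{Time Averages of Quartic Monomials}

\begin{lemma}\label{ergodic}
Let $\tau^{-1/16}\le\kappa\le1$, with $\tau$ large and $\Lambda\ge\tau$. Let $\hat f_i$ be supported in $B(c_i,\kappa)$, and suppose that one of the $c_i$ is at distance at least $10\kappa$ from the other three. Then, for a fixed Schwartz norm $\|\cdot\|_{\mathcal S}$,
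\[
\big\|\Av\big(a(f_1)^*a(f_2)^*a(f_3)a(f_4)\big)\big\|\lesssim\tau^{-1/8}\prod_i\|f_i\|_{\mathcal S}.
\]
\end{lemma}

\begin{proof}
Taking the adjoint and reordering if necessary, we may assume that $c_1$ is the isolated center. Normalize $\|f_i\|_{\mathcal S}=1$, and write $f_{i,y}=f_i(\cdot-y)$. Fix $h$ with $\|h\|_2=1$ and $\hat h\in C_c^\infty(B(0,1))$, and let
\[
h_{Y,k}(y)=\tau^{-3/4}h\big(\tau^{-1/2}(y-Y)\big)e^{ik\cdot y}.
\]
We have $\mathsf U_sa(f)=a(e^{-is\Delta}f)$. Resolving the first field in the packets $h_{Y,k}$ shows that the operator to be bounded is
\[
\int\frac{dY\,dk}{(2\pi)^3}\,a(h_{Y,k})^*\,\frac1\tau\int_0^\tau X_s\,ds,\qquad X_s=\int b(s,y)\,\mathsf U_s\big(a(f_{2,y})^*a(f_{3,y})a(f_{4,y})\big)dy,
\]
where $b(s,y)=\eta_\Lambda(y)\la e^{is\Delta}h_{Y,k},f_{1,y}\ra$. This coefficient vanishes unless $|k-c_1|\le2\kappa$. The packet does not spread for $0\le s\le\tau$, so
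\[
|b(s,y)|\lesssim\beta(Y)\,\tau^{-3/4}\big\la\tau^{-1/2}(y-Y-2ks)\big\ra^{-40},\qquad\beta(Y)=\Lambda^{-3}\la Y/\Lambda\ra^{-4}.
\]
A factor $\la c_1\ra^4$ has been absorbed in $\|f_1\|_{\mathcal S}$ here.

The anticommutator of the cubic monomial at $(s,y)$ with the adjoint of the one at $(s',y')$ has norm at most
\begin{equation}\label{anti}
C\sum_{i,j\ge2}\big|\la f_{i,y},e^{i(s-s')\Delta}f_{j,y'}\ra\big| .
\end{equation}
For $s=s'$ this is integrable in $y-y'$. So \eqref{odd} and Schur's test give $\|X_s\|\lesssim\|b(s)\|_2\lesssim\beta(Y)$.

Now let $|s-s'|\ge\tau^{3/4}$. Suppose that $y$ and $y'$ lie within $\tau^{5/8}$ of $Y+2ks$ and $Y+2ks'$. The phase of the Fourier integral for \eqref{anti} has gradient $y-y'-2(s-s')\xi$. Since $|\xi-k|\ge7\kappa$ on $\operatorname{supp}\hat f_j$, its size is at least $\kappa|s-s'|$. Each integration by parts gains $(\kappa^2|s-s'|)^{-1}\le\tau^{-5/8}$, so \eqref{anti} is $O(\tau^{-5})$. The other values of $y,y'$ are controlled by the decay of $b$. Thus $\|\{X_s^*,X_{s'}\}\|\lesssim\tau^{-1}\beta(Y)^2$.

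By \eqref{odd} again,
\[
\Big\|\frac1\tau\int_0^\tau X_s\,ds\Big\|^2\le\frac1{\tau^2}\iint\|\{X_s^*,X_{s'}\}\|\,ds\,ds'\lesssim\tau^{-1/4}\beta(Y)^2 .
\]
Integrating in $Y$ and $k$ completes the proof.
\end{proof}

\end{document}
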